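\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{\sc Nucleation, Growth and the Lifetime of Travelling Waves in Stochastic Bistable Reaction-Diffusion Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the small noise limit of unbalanced bistable reaction-diffusion equations on $\R^d$, $d\ge1$, driven by translation invariant additive noise of strength $\sigma$. On a length and time scale $\exp[(E+o(1))/((d+1)\sigma^2)]$, where $E$ is the nucleation barrier, the solution converges in law to the Kolmogorov--Johnson--Mehl--Avrami process: droplets of the stable phase appear at the points of a Poisson process and expand at the speed of the deterministic travelling wave. This proves Avrami's law for these equations and shows that a planar wave has a Weibull distributed lifetime. The main tool is a threshold theorem with an exponentially small window, valid for forced equations and for solutions that are not localised.
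\end{abstract}

\section{Introduction}

This paper describes the fate of travelling fronts in the stochastic reaction-diffusion equation
\begin{equation}\label{eq:main}
\mathrm du=[\Delta u+f(u)]\,\mathrm dt+\sigma\,\mathrm dW^Q_t
\end{equation}
on the full space $\R^d$, for any $d\ge1$. The noise is white in time and translation invariant in space. The nonlinearity is bistable, the main example being $f(u)=u(1-u)(u-a)$ with $0<a<\frac12$. When $\sigma=0$, the stable state $u=1$ invades the metastable state $u=0$ through a planar wave $\Phi_0(x_1-c_0t)$ with $c_0>0$.

\paragraph{Localised noise}
Van den Bosch, Hamster and Hupkes \cite{BHH} studied waves on cylinders under noise of the form $\sigma g(u)\,\mathrm dW^Q_t$. They obtained expansions for the speed and shape, conditioned on the event that the wave stays intact during a time that is exponentially long in a power of $\sigma^{-1}$. Their work builds on \cite{HH1,HH2,BH1}; see also \cite{MacL}, and \cite{BH2} for planar waves on the full space. An essential assumption in \cite{BHH} is that $g$ vanishes at both end states of the wave. The noise is then confined to the interface, and the perturbation can be kept small in a Sobolev norm.

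Thermal noise does not have this property. In \eqref{eq:main} large fluctuations occur immediately somewhere in space, so there is no global stability event to condition on. The underlying questions still make sense. How fast does the wave move, how long does it survive, and what replaces it?

\paragraph{Nucleation and growth}
The expected answer goes back to Kolmogorov \cite{Kol}, Johnson and Mehl \cite{JM} and Avrami \cite{Avr}. They postulated that droplets of the stable phase are born independently, at some rate $J$ per unit volume, and then expand at a fixed speed $c$. The fraction of space that is still untransformed at time $t$ is then
\begin{equation}\label{eq:avrami}
\exp\Big(-\frac{b_d}{d+1}\,J\,c^d\,t^{d+1}\Big),
\end{equation}
where $b_d$ is the volume of the unit ball. This is the standard description of the kinetics of first order phase transitions.

We derive it from \eqref{eq:main}. Theorem \ref{thm:main} provides a rate $J_\sigma=\exp[-(E+o(1))/\sigma^2]$ such that the whole random field $u$, viewed on the scale $L_\sigma=J_\sigma^{-1/(d+1)}$, converges in law to this nucleation and growth process with $c=c_0$. In particular, a planar wave keeps its speed until it runs into a droplet that was born ahead of it. This happens after a time of order $L_\sigma$, far shorter than the time $1/J_\sigma$ needed to nucleate in a given bounded region.

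\paragraph{Sharp thresholds}
A space-time region of size $L_\sigma$ contains exponentially many large fluctuations, some of which come very close to nucleating. To get a limit law, rather than bounds on an exponent, we must show that each of them either disappears or becomes a growing droplet, and that this is decided by the noise nearby.

The key is a deterministic statement, Proposition \ref{prop:threshold}. Suppose that a solution has not returned to the metastable state after a long period $T$ of weak forcing. Then raising it by $e^{-\mu T}$ produces a growing droplet. For $T\gg\sigma^{-2}$, such a perturbation changes the law of the noise by an amount that is negligible even after summing over the whole region. Undecided fluctuations therefore do not occur. The argument needs no information about critical droplets and does not use reversibility.

\paragraph{Broader context}
Metastability for \eqref{eq:main} on bounded domains is well understood \cite{FJ,SS}, in one dimension up to sharp prefactors \cite{BG,Bar}. Growth plays no role in the time scale there. In infinite volume, the closest results concern Ising dynamics. Dehghanpour and Schonmann \cite{DS}, Schonmann and Shlosman \cite{ScS} and Cerf and Manzo \cite{CM} determined the logarithm of the relaxation time to leading order, and the balance between nucleation and growth behind our factor $1/(d+1)$ is the one used in these works. Sharp asymptotics for the first critical droplet in a large volume were obtained in \cite{BdHS}. We are not aware of an earlier proof of the full scaling limit, or of \eqref{eq:avrami}, for a stochastic PDE.

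Sharp thresholds between extinction and propagation for localised solutions of the unforced equation were established in \cite{Zla,DM,Pol}. Our proof divides a derivative of the solution by a positive solution of the linearised equation, an idea taken from the literature on De Giorgi's conjecture \cite{BCN}. Iterating a deterministic spreading estimate over blocks follows \cite{DN}, and the truncated heat kernel in \S\ref{sec:path} is borrowed from \cite{Hai}.

\paragraph{Outline}
The results are stated in \S\ref{sec:mr}. The deterministic estimates are in \S\ref{sec:calm}. In \S\ref{sec:nuc} we define the nucleation sites, compute their rate and show that they become Poisson. We control the growth of droplets in \S\ref{sec:prop}, where the proof is completed.

\section{Main Results}\label{sec:mr}

\subsection{Assumptions}

Our conditions on the nonlinearity and the noise are as follows.
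\begin{itemize}
\item[(Hf)] The function $f\in C^2(\R)$ vanishes exactly at $0$, $a$ and $1$, where $0<a<1$. We have $f'(a)>0$ and $\int_0^1f>0$. There are $\kappa,\theta>0$ such that $f'\le-\kappa$ on $(-\infty,5\theta]\cup[1-5\theta,\infty)$.
\item[(Hq)] We have $W^Q=\rho*W$, where $W$ is a cylindrical Wiener process on $L^2(\R^d)$. Either $\rho\in L^2(\R^d)$ is non-negative and compactly supported with $\int\rho=1$, or $d=1$ and $\rho$ is the Dirac mass at the origin.
\end{itemize}
The second option in (Hq) is space-time white noise. Under (Hf) there is a unique speed $c_0>0$ for which
\[
\Phi_0''+c_0\Phi_0'+f(\Phi_0)=0,\qquad \Phi_0(-\infty)=1,\qquad\Phi_0(+\infty)=0
\]
has a solution, and $\Phi_0$ is decreasing \cite{FM,AW}. Such a wave also exists for $f+\nu$ when $|\nu|$ is small, and its speed and end states depend continuously on $\nu$.

A compactly supported $h\in L^2([0,\infty)\times\R^d)$ is called \emph{admissible} if the solution to
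\begin{equation}\label{eq:control}
\partial_tw=\Delta w+f(w)+\rho*h,\qquad w(0)=0,
\end{equation}
tends to $1$ locally uniformly as $t\to\infty$. The \emph{nucleation barrier} is
\[
E=\inf\big\{\tfrac12\|h\|_{L^2}^2: h\text{ is admissible}\big\}.
\]

\begin{remark}
For white noise, the classical computation for gradient systems (cf.\ \cite{FJ}) identifies $E$ with twice the energy of the critical droplet. This gives $E=4\int_0^{u_*}\sqrt{2V(u)}\,\mathrm du$, where $V(u)=-\int_0^uf$ and $u_*\in(a,1)$ is the zero of $V$. We do not use this formula.
\end{remark}

The initial conditions should describe a macroscopic region $\mathcal O$ that is occupied by the stable phase. The scale $L_\sigma\to\infty$ is the one provided by Theorem \ref{thm:main}.
\begin{itemize}
\item[(H$u_0$)] The functions $u^\sigma_0$ are deterministic and continuous, with $|u_0^\sigma|\le2$. There is an open set $\mathcal O\subset\R^d$, possibly empty, such that $u^\sigma_0(L_\sigma x)$ converges locally uniformly to $1$ on $\mathcal O$ and to $0$ on $\R^d\setminus\overline{\mathcal O}$ as $\sigma\to0$.
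\end{itemize}

\subsection{Scaling limit}

Let $\Pi$ be a Poisson process of unit intensity on $(0,\infty)\times\R^d$. The backward cone
\[
\mathcal K(t,x)=\{(s,x'):0<s<t,\ |x-x'|<c_0(t-s)\}
\]
has volume $b_dc_0^dt^{d+1}/(d+1)$. The Kolmogorov--Johnson--Mehl--Avrami process is
\begin{equation}\label{eq:X}
X(t,x)=\begin{cases}1&\text{if }\dist(x,\mathcal O)<c_0t\text{ or }\Pi\cap\mathcal K(t,x)\ne\emptyset,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{thm}[see \S\ref{sec:final}]\label{thm:main}
Assume \textnormal{(Hf)} and \textnormal{(Hq)}. Then $0<E<\infty$, and there are rates $J_\sigma>0$ with
\begin{equation}\label{eq:arr}
\lim_{\sigma\to0}\sigma^2\ln J_\sigma=-E
\end{equation}
for which the following holds. Put $L_\sigma=J_\sigma^{-1/(d+1)}$ and let $u^\sigma$ solve \eqref{eq:main} with initial conditions that satisfy \textnormal{(H$u_0$)}. Then, as $\sigma\to0$,
\[
u^\sigma(L_\sigma t,L_\sigma x)\longrightarrow X(t,x)
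\]
in law in $L^1_{\rm loc}([0,\infty)\times\R^d)$. The convergence in law also holds jointly at any finite collection of points $(t,x)$ with $t>0$ and $\dist(x,\mathcal O)\ne c_0t$.
\end{thm}

The rate $J_\sigma$ is defined in \eqref{eq:J} by the probability of a local event and does not depend on the initial condition. We do not compute its prefactor. The proof uses the comparison principle throughout and does not cover systems.

\subsection{Wave properties}

Both corollaries below assume (Hf) and (Hq), and involve the function
\[
\mathcal S(t)=\exp\Big(-\frac{b_dc_0^d}{d+1}\,t^{d+1}\Big).
\]

\begin{cor}[Avrami's law]
Let $u^\sigma(0)=0$ and $t>0$. Then the volume fraction of $\{x:u^\sigma(L_\sigma t,x)<\frac12\}$ in $\R^d$ exists and is almost surely constant. It converges to $\mathcal S(t)$ as $\sigma\to0$.
\end{cor}
\begin{proof}
The field $u^\sigma(L_\sigma t,\cdot)$ is a translation equivariant function of white noise, and hence ergodic. The fraction therefore equals $\PP(u^\sigma(L_\sigma t,0)<\frac12)$. Apply Theorem \ref{thm:main} with $\mathcal O=\emptyset$.
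\end{proof}

\begin{cor}[Speed and lifetime of a planar wave]
Let $u^\sigma(0,x)=\Phi_0(x_1)$ and $t>0$. Then
\[
\lim_{\sigma\to0}\PP\big(u^\sigma(L_\sigma t,L_\sigma x)<\tfrac12\big)=\begin{cases}0&\text{if }x_1<c_0t,\\ \mathcal S(t)&\text{if }x_1>c_0t.\end{cases}
\]
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:main} with $\mathcal O=\{x_1<0\}$.
\end{proof}

The cones $\mathcal K(t,c_0te_1)$ increase with $t$. In the limit, the part of the front that travels along the first axis is thus absorbed by a droplet at a random time with survival function $\mathcal S$. This is a Weibull law with shape parameter $d+1$.

\subsection{Pathwise formulation}\label{sec:path}

We extend the white noise $\dot W$ to all $t\in\R$, and write $B(x,r)$ for closed balls. Fix a kernel $S$ on $\R^{1+d}$ that is supported in $[0,1]\times B(0,1)$, is smooth away from the origin, equals the heat kernel near the origin and has $\int S=0$. Then $\tilde S=\delta_0-(\partial_t-\Delta)S$ is smooth with $\int\tilde S=1$. For $h\in L^2(\R^{1+d})$ we put
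\[
z_h=S*\rho*h,\qquad y_h=\tilde S*\rho*h,
\]
and we define the random fields $(z,y)$ in the same way with $h$ replaced by $\sigma\dot W$. Their properties are listed in Appendix \ref{app}. Since $(\partial_t-\Delta)z_h=\rho*h-y_h$, the function $v=u-z$ solves
\begin{equation}\label{eq:v}
\partial_tv=\Delta v+f(v+z)+y.
\end{equation}
In the same way, $w$ solves the equation in \eqref{eq:control} exactly when $w-z_h$ solves \eqref{eq:v} for $(z_h,y_h)$.

Almost surely, $z$ and $y$ are continuous and grow at most linearly in $x$, locally uniformly in $t$. The barriers in \S\ref{sec:nuc} and the upper bound on $f'$ then give a unique solution to \eqref{eq:v} of at most linear growth, together with a comparison principle. This defines the solution to \eqref{eq:main}.

\section{Calm regions}\label{sec:calm}

In this section $z$ and $y$ are deterministic continuous functions. We fix $M\ge2$, assume $|z|\le M$, and write $\Lambda=1+\sup_{|u|\le6M}|f'(u)|$. All constants may depend on $M$. A set is \emph{$\delta$-calm} if $|z|+|y|\le\delta$ on it.

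The first result says that both phases are displaced at speed close to $c_0$ in calm regions.

\begin{prop}[see \S\ref{sec:speed}]\label{prop:speed}
Assume \textnormal{(Hf)}, and pick $0<c_-<c_0<c_+$ and $0<\eps\le\theta$. There are $\tau_0,R,R',\delta>0$ with the following property. Let $\tau\in[\tau_0,2\tau_0]$ and let $v$ solve \eqref{eq:v} with $|v|\le M$ on a $\delta$-calm cylinder $[t-\tau,t]\times B(x,R')$. Then:
\begin{itemize}
\item[(i)] $-\eps\le v(t,x)\le1+\eps$;
\item[(ii)] if $v(t-\tau,\cdot)\ge1-2\theta$ on $B(x,R)$, then $v(t,\cdot)\ge1-\eps$ on $B(x,R+c_-\tau)$;
\item[(iii)] if $v(t-\tau,\cdot)\le2\theta$ on $B(x,c_+\tau)$, then $v(t,x)\le\eps$.
\end{itemize}
\end{prop}

Item (ii) can be iterated. If $t\ge s+\tau_0$ and $[s,t]\times B(x,R'+c_-(t-s))$ is $\delta$-calm, then
\begin{equation}\label{eq:grow}
v(s,\cdot)\ge1-2\theta\text{ on }B(x,R)\quad\Longrightarrow\quad v(t,\cdot)\ge1-\eps\text{ on }B(x,R+c_-(t-s)).
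\end{equation}
Let $R_0$ be the radius $R$ obtained for $c_-=c_0/2$, $c_+=2c_0$ and $\eps=\theta$. We say that $v$ has a \emph{droplet} at $(t,x)$ if $v(t,\cdot)\ge1-\theta$ on $B(x,R_0)$. A solution of the unforced equation on $\R^d$ with $|v|\le M$ that is at least $1-2\theta$ on a ball of radius $R_0$ tends to $1$ locally uniformly.

The second result is the threshold theorem.

\begin{prop}[see \S\ref{sec:thr}]\label{prop:threshold}
Assume \textnormal{(Hf)}. There are $\delta_*\in(0,\theta]$ and $\mu,K_1,T_1>0$ with the following property. Let $T\ge T_1$ and suppose that
\[
\mathcal C_T(t,x)=[t-T,t]\times B(x,K_1T)
\]
is $\delta_*$-calm. Let $v$ be a solution and $\tilde v$ a supersolution to \eqref{eq:v} on this cylinder, both bounded by $M$. If $v(t,x)\ge\theta$ and $\tilde v\ge v+e^{-\mu T}$ on $\mathcal C_T(t,x)$, then $\tilde v$ has a droplet contained in $\mathcal C_T(t,x)$.
\end{prop}

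\subsection{Speed bounds}\label{sec:speed}

We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $K=\Lambda+d+1$.

\begin{lem}\label{lem:loc}
Let $v_1$ be a subsolution to \eqref{eq:v} for $(z_1,y_1)$ and $v_2$ a supersolution for $(z_2,y_2)$ on $[s,s+T]\times B(x_0,r)$, with $|v_i|\le4M$. Suppose that $|z_1-z_2|+|y_1-y_2|\le\delta$ and $v_1(s,\cdot)\le v_2(s,\cdot)+\delta$ for some $\delta\ge0$. Then
\[
v_1(t,x)-v_2(t,x)\le\delta e^{2\Lambda(t-s)}+8Me^{K(t-s)+\langle x-x_0\rangle-r}.
\]
\end{lem}
\begin{proof}
The difference $w=v_1-v_2$ satisfies $\partial_tw\le\Delta w+\Lambda|w|+\Lambda\delta$. The stated bound satisfies the reverse inequality, since $\Delta e^{\langle x\rangle}\le(d+1)e^{\langle x\rangle}$, and it dominates $w$ on the parabolic boundary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:speed}]
It suffices to prove the statements for $z=y=0$ on all of $\R^d$, with $\eps/2$ in place of $\eps$, for some $R$ and all large $\tau$. Lemma \ref{lem:loc} then provides $R'$ and $\delta$. Take $x=0$ and start at time zero. Item (i) follows by comparison with $\dot v=f(v)$.

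For small $\nu>0$, let $(\Phi_\pm,s_\pm)$ be the waves for $f\pm\nu$, with limits $p_\pm$ at $+\infty$ and $P_\pm$ at $-\infty$. Then $p_-<0<p_+$ and $P_-<1<P_+$. Choose $\nu$ so that these limits lie within $\eps/4$ of $0$ and $1$, and so that $c_-<s_-$ and $s_+<c_+$. Consider
\[
\underline v(t,x)=\Phi_-(\langle x\rangle-r_1-s_-t),\qquad \overline v(t,x)=\Phi_+(r_2-s_+t-\langle x\rangle).
\]
They solve the equations with nonlinearities $f-\nu$ and $f+\nu$, up to errors bounded by $(|\Phi_\pm''|+d|\Phi_\pm'|)/\langle x\rangle$. These derivatives vanish at infinity. Hence there is $r_*$ such that $\underline v$ is a subsolution for $f$ when $r_1=r_*$, and $\overline v$ is a supersolution for $f$ as long as $r_2-s_+t\ge r_*$.

Comparison with the ODE and Lemma \ref{lem:loc} give $t_1$ and $r_3$, independent of $R$ and $\tau$, with the following properties. We have $p_-/2\le v(t_1,\cdot)\le(1+P_+)/2$ everywhere. In case (ii) we have $v(t_1,\cdot)\ge P_-$ on $B(0,R-r_3)$, and in case (iii) we have $v(t_1,\cdot)\le p_+$ on $B(0,c_+\tau-r_3)$.

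In case (ii) it follows that $v(t_1,\cdot)\ge\underline v(0,\cdot)$ if $R$ is large. In case (iii) it follows that $v(t_1,\cdot)\le\overline v(0,\cdot)$ with $r_2=c_+\tau-r_4$, for a large constant $r_4$. The comparison principle gives both claims once $\tau$ is large.
\end{proof}

\subsection{The threshold theorem}\label{sec:thr}

We use the parabolic Harnack inequality \cite{Lie} in the following form. If $D\ge0$ solves $\partial_tD=\Delta D+VD$ with $|V|\le\Lambda$ on a sufficiently large cylinder with top centre $(0,0)$, then on any given compact subset of $\{t<0\}$ it is bounded by a constant times $D(0,0)$. The main step is a Liouville theorem.

\begin{lem}\label{lem:liouville}
Let $v$ be a bounded solution to $\partial_tv=\Delta v+f(v)$ on $(-\infty,0]\times\R^d$ with $v(0,0)\ge\theta$. Suppose that
\begin{equation}\label{eq:lin}
\partial_tD=\Delta D+f'(v)D
\end{equation}
has a solution $D\ge0$ on $\{t<0\}$ with $D\ge1$ on $\mathcal A=\{v>\theta\}\cap\{t\le-1\}$. Then $v\equiv1$.
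\end{lem}
\begin{proof}
Comparison with the ODE shows that $0\le v\le1$, and that
\begin{equation}\label{eq:back}
\sup_xv(t,x)>\theta\qquad\text{for all }t<0,
\end{equation}
because $f<0$ on $(0,\theta]$. The gradient of $v$ is bounded, so
\[
\beta=\sup_{\mathcal A}|\nabla v|/D
\]
is finite. For a unit vector $e$, the function $\partial_ev-\beta D$ solves \eqref{eq:lin}, is bounded from above and is non-positive on $\mathcal A$. At the other points of $\{t\le-1\}$ we have $f'(v)\le-\kappa$. Its positive part is hence a bounded subsolution for $\partial_t-\Delta+\kappa$ on $\{t\le-1\}$, and must vanish. This shows that
\[
|\nabla v|\le\beta D\qquad\text{on }\{t\le-1\}.
\]

Suppose that $\beta>0$. Choose $(t_k,x_k)\in\mathcal A$ and unit vectors $e_k\to e$ such that $\partial_{e_k}v/D\to\beta$ at these points. The values $D(t_k,x_k)$ are then bounded, so the non-negative solutions $w_k=\beta D-\partial_{e_k}v$ to \eqref{eq:lin} satisfy $w_k(t_k,x_k)\to0$. Translate $(t_k,x_k)$ to the origin. By the Harnack inequality, the translates of $w_k$ tend to zero locally uniformly on $\{t<0\}$. Along a subsequence, the translates of $v$ and their gradients converge locally uniformly to a bounded solution $\hat v$ and its gradient. We have $\hat v(0,0)\ge\theta$ and
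\[
\partial_e\hat v\ge\beta\qquad\text{on }\{\hat v>\theta\}\cap\{t<0\}.
\]
This set is non-empty by \eqref{eq:back}, applied to $\hat v$. Starting from one of its points and moving in the direction $e$, we never leave it, and $\hat v$ grows linearly. This contradicts boundedness.

Hence $\beta=0$, and $v$ is a non-zero solution to $\dot v=f(v)$. If $v\not\equiv1$, then $v(t)\to a$ as $t\to-\infty$. For some $t_0\le-1$ we then have $D\ge1$ and $f'(v)\ge f'(a)/2$ on $\{t\le t_0\}$. This implies $D(t_0,\cdot)\ge e^{f'(a)(t_0-t)/2}$ for every $t<t_0$, which is impossible.
\end{proof}

\begin{lem}\label{lem:double}
There are $\delta_*\in(0,\theta]$ and an integer $\tau\ge R_0+2$ with the following property. Let $v$ solve \eqref{eq:v} with $|v|\le M$ on the $\delta_*$-calm cylinder $[-\tau,0]\times B(0,\tau)$, and let $D\ge0$ solve $\partial_tD=\Delta D+f'(v+z)D$ there. Suppose that $v(0,0)\ge\theta$, and that $D\ge1$ at all points of the cylinder with $t\le-1$ and $v\ge\theta$. Then $D(0,0)\ge2$, or $v$ has a droplet at $(0,0)$.
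\end{lem}
\begin{proof}
Otherwise there are counterexamples $(v_j,D_j)$ for $\tau=j$ and $\delta_*=1/j$. By interior estimates, a subsequence of $v_j$ converges locally uniformly on $\{t\le0\}$ to a bounded solution $v$ of the unforced equation. It satisfies $v(0,0)\ge\theta$ and $v\not\equiv1$. Since $D_j(0,0)<2$, the Harnack inequality and interior estimates allow us to assume that $D_j$ converges locally uniformly on $\{t<0\}$. The limits contradict Lemma \ref{lem:liouville}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:threshold}]
Take $\delta_*$ and $\tau$ from Lemma \ref{lem:double}, and put $K_1=2\tau$ and $\mu=(\ln2)/(2\tau)$. We may assume that $(t,x)=(T,0)$. Suppose that $\tilde v$ has no droplet in the cylinder.

For $0\le\lambda\le e^{-\mu T}$, let $v^\lambda$ solve \eqref{eq:v} in the cylinder with data $v+\lambda$ on the parabolic boundary. Then $v\le v^\lambda\le\tilde v$, so $v^\lambda$ has no droplet and $v^\lambda(T,0)\ge\theta$. The derivative $D=\partial_\lambda v^\lambda$ solves the linearised equation with boundary data $1$. In particular, $D\ge e^{-\Lambda\tau}$ on $\{s\le\tau\}$.

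We claim that for every integer $\tau\le j\le\lceil T\rceil$,
\[
D(s,x')\ge e^{-\Lambda\tau}2^{\lfloor s/\tau\rfloor-1}
\]
whenever $s\le\min\{j,T\}$, $|x'|\le K_1T-\tau j$ and $v^\lambda(s,x')\ge\theta$. This is true for $j=\tau$. To pass from $j$ to $j+1$, take $s\in(j,j+1]$. The induction hypothesis gives $D\ge e^{-\Lambda\tau}2^{\lfloor s/\tau\rfloor-2}$ at all points of $[s-\tau,s-1]\times B(x',\tau)$ where $v^\lambda\ge\theta$. Lemma \ref{lem:double} doubles this bound at $(s,x')$, as required.

Integrating the resulting bound for $D(T,0)$ over $\lambda$ yields
\[
2M\ge e^{-\mu T}e^{-\Lambda\tau}2^{T/\tau-2}=\tfrac14e^{-\Lambda\tau}e^{\mu T},
\]
which is false for large $T$.
\end{proof}

\section{Nucleation}\label{sec:nuc}

From now on (Hf) and (Hq) are in force, and $(z,y)$ are the random fields of \S\ref{sec:path}. In this section we introduce a set of nucleation sites that depends locally on the noise, and determine its statistics.

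We first check that $0<E<\infty$. If $\|h\|_{L^2}$ is small, then so are $z_h$ and $y_h$. The constant $\theta$ is then a supersolution to \eqref{eq:v}, so $h$ is not admissible. On the other hand, let $h$ equal $2+\max_{[0,1]}|f|$ on $[0,1]\times B(0,r)$ and zero elsewhere. For large $r$, the solution to \eqref{eq:control} at time one is close to that of the corresponding ODE on any fixed ball. It exceeds $1-\theta$ there, so $h$ is admissible.

Our scales are powers of $n$, where
\[
n=\lceil1/\sigma\rceil,\qquad\eta=e^{-n^{5/2}},\qquad L_*=e^{(E+1)/\sigma^2}.
\]
A unit cell of the lattice $\mathbb Z^{1+d}$ is a \emph{defect} if $|z|+|y|>\sigma^{1/2}$ somewhere in it. A set is \emph{calm} if it meets no defect. For any fixed $\delta$, calm sets are $\delta$-calm once $\sigma$ is small. By \eqref{eq:tail}, a given set of size polynomial in $n$ is calm with probability tending to one.

Next we fix $M$. Put $\omega(x)=\langle x/L_*\rangle$. By \eqref{eq:tail} and a union bound, we can choose $M_0\ge C_S\sqrt{2E+2}+1$, with $C_S$ as in \eqref{eq:CS}, such that
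\begin{equation}\label{eq:M0}
|z|+|y|\le M_0\,\omega\qquad\text{on }[0,L_*]\times\R^d
\end{equation}
with probability tending to one. Recall that $f(u)\le-\kappa(u-1)$ for $u\ge1$ and $f(u)\ge-\kappa u$ for $u\le0$. Hence there is $M_1\ge M_0+2$ such that $\pm M_1\omega$ are super- and subsolutions to \eqref{eq:v} under \eqref{eq:M0}, and such that the constants $\pm m$ with $m\ge M_1$ are super- and subsolutions wherever $|z|+|y|\le2M_0+1$. We set $M=2M_1$.

A function $v$ has a \emph{large droplet} at $(t,x)$ if $v(t,\cdot)\ge1-\theta$ on $B(x,n^3)$. For $\mathbf p=(t,x)\in\mathbb Z^{1+d}$, let $U_{\mathbf p}$ be the solution to \eqref{eq:v} on
\[
[t-n^7,t]\times B(x,n^8)
\]
that equals $-M$ on the parabolic boundary. We call $\mathbf p$ a \emph{nucleation site} if $U_{\mathbf p}$ has a large droplet at $\mathbf p$, and write $\mathcal N$ for the set of these sites. Replacing $y$ by $y+\eta$ defines $U^\eta_{\mathbf p}\ge U_{\mathbf p}$ and $\mathcal N^\eta\supset\mathcal N$.

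The set $\mathcal N$ is stationary, and its restrictions to regions at distance $n^9$ or more are independent. We define
\begin{equation}\label{eq:J}
J_\sigma=n^{-10(d+1)}\,\PP\big(\mathcal N\cap[0,n^{10})^{1+d}\ne\emptyset\big),\qquad L=L_\sigma=J_\sigma^{-1/(d+1)}.
\end{equation}

\begin{prop}[see \S\ref{sec:good}]\label{prop:good}
Let $\mathcal R=[0,L_*]\times B(0,L_*)$, and let $v=u-z$ for a solution to \eqref{eq:main} with $|u(0)|\le2$. There is an event $\mathcal G$ with $\PP(\mathcal G)\to1$ on which the following hold.
\begin{itemize}
\item[(G1)] We have $|z|+|y|\le2M_0$ and $|v|\le M$ on $\mathcal R$.
\item[(G2)] Every space-time ball of radius $n^{12}$ with centre in $\mathcal R$ meets at most $n^2$ defects.
\item[(G3)] We have $\mathcal N^\eta\cap\mathcal R=\mathcal N\cap\mathcal R$.
\end{itemize}
\end{prop}

\begin{prop}[see \S\ref{sec:barrier}]\label{prop:barrier}
Let $0<E'<E$. There are $T,\eps'>0$ such that, for small $\sigma$, the following holds with probability at least $1-e^{-E'/\sigma^2}$. We have $|z|+|y|\le M_0$ on $[0,2n^7]\times B(0,n^8)$. Moreover, let $T+1\le t\le2n^7$ and let $v$ solve \eqref{eq:v} on $[0,t]\times B(0,n^8)$ with $|v|\le M$ and $v(0,\cdot)+z(0,\cdot)\le\eps'$. Then $v(t,x)\le2\theta$ for all $|x|\le n^8/2$ for which $\mathcal C_T(t,x)$ is calm.
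\end{prop}

\begin{prop}[see \S\ref{sec:poisson}]\label{prop:poisson}
The limit \eqref{eq:arr} holds. For every bounded set $A\subset\R^{1+d}$ whose boundary has measure zero, we have
\[
\lim_{\sigma\to0}\PP(\mathcal N\cap LA=\emptyset)=e^{-|A|}.
\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:good}}\label{sec:good}

Item (G1) follows from \eqref{eq:M0} and the barriers $\pm M_1\omega$.

Among any $n^2$ cells we can select $n^2/C$ on which the restrictions of $(z,y)$ are independent. By \eqref{eq:tail}, the probability that a given ball of radius $2n^{12}$ meets more than $n^2$ defects is at most
\begin{equation}\label{eq:defects}
\big(Cn^{12(d+1)}e^{-n/C}\big)^{n^2/C}\le e^{-n^3/C'}.
\end{equation}
A union bound over $O(L_*^{d+1})$ centres gives (G2).

Let $h$ equal $\eta$ on a neighbourhood of fixed width of the cylinder that defines $U_{\mathbf p}$, and zero elsewhere. Replacing $\sigma\dot W$ by $\sigma\dot W+h$ replaces $(z,y)$ by $(z,y+\eta)$ on that cylinder. Since $\mathcal N\subset\mathcal N^\eta$, the bound \eqref{eq:TV} gives
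\[
\PP(\mathbf p\in\mathcal N^\eta\setminus\mathcal N)=\PP(\mathbf p\in\mathcal N^\eta)-\PP(\mathbf p\in\mathcal N)\le\|h\|_{L^2}/\sigma\le n^Ce^{-n^{5/2}}.
\]
Summing over $\mathbf p\in\mathcal R$ gives (G3). \qed

\subsection{Subcritical controls}\label{sec:barrier}

We show that a control with action below $E$ leaves no lasting trace, even if it is spread over an arbitrarily large region and is helped by a small uniform forcing. For small $\nu>0$, let $p(\nu)>0$ be the smallest zero of $f+\nu$.

\begin{lem}\label{lem:sub}
Let $0<E'<E$. There are $T,\nu>0$ with the following property. Let $\frac12\|h\|^2_{L^2}\le E'$, and let $v$ solve \eqref{eq:v} for $(z_h,y_h+\nu)$ with $v(0,\cdot)=p(\nu)-z_h(0,\cdot)$. Then $v(t,x)\le\theta$ whenever $t\ge T+1$ and $|z_h|+|y_h|\le\delta_*/2$ on $\mathcal C_T(t,x)$.
\end{lem}
\begin{proof}
Fix a large $T$, to be specified at the end. Suppose that there are counterexamples $(h_j,v_j)$ with $\nu_j\to0$. The function $v_j+z_{h_j}$ only depends on the restriction of $h_j$ to $\{t>0\}$, and the same is true for $(z_{h_j},y_{h_j})$ on $\{t\ge1\}$. We may hence assume that $h_j$ vanishes for $t<0$, and extend $v_j$ to negative times by the constant $p(\nu_j)$. We have $|v_j|\le M_1$.

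Call $(t,x)$ a violation if $v_j(t,x)>\theta$ and $|z_{h_j}|+|y_{h_j}|\le\delta_*/2$ on $\mathcal C_T(t,x)$. Violations exist, and they occur at positive times only. Select one whose time is within $1$ of the infimum, and translate it to the origin. Along a subsequence, the translates of $h_j$ converge weakly to some $h$ with $\frac12\|h\|_{L^2}^2\le E'$. The translates of $v_j$ converge locally uniformly to a solution $v$ for $(z_h,y_h)$. We only consider $t\le0$, and set $h=0$ for $t>0$. The limit satisfies $v(0,0)\ge\theta$, and $\mathcal C_T=\mathcal C_T(0,0)$ is $\delta_*/2$-calm for $(z_h,y_h)$.

Since $h\in L^2$, there is $t_0\le-2$ such that $|z_h|+|y_h|\le\delta_*/4$ on $\{t\le t_0\}$. There were no violations before time $-1$, so $v\le\theta$ on $\{t\le t_0\}$.

Let $h^k$ be the restriction of $h$ to $[-k,0]\times B(0,k)$, and let $v^k$ be the solution for $(z_{h^k},y_{h^k})$ that vanishes for $t\le-k$. At the points of $\{t\le t_0\}$ where $v>v^k$, the bound $f'\le-\kappa$ gives
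\[
(\partial_t-\Delta)(v-v^k)\le-\kappa(v-v^k)+\Lambda C_S\|h-h^k\|_{L^2}.
\]
Hence $v-v^k\le\kappa^{-1}\Lambda C_S\|h-h^k\|_{L^2}$ on $\{t\le t_0\}$. Lemma \ref{lem:loc} now shows that $\sup_{\mathcal C_T}(v-v^k)_+\to0$ as $k\to\infty$.

Put $\eta'=e^{-\mu T/2}$. Let $g$ equal $\eta'$ on a neighbourhood of $\mathcal C_T$ of fixed width, and zero elsewhere. We choose the width so that $(z_g,y_g)=(0,\eta')$ on $\mathcal C_T$, and so that $\rho*g=\eta'$ within distance two of $\mathcal C_T$. Let $\tilde v$ be the solution for the control $h^k+g$ that vanishes in the distant past. The function $\varphi=\tilde v+z_g-v^k$ is the difference of two solutions to the equation in \eqref{eq:control}. As $\rho*g\ge0$, it is non-negative and satisfies $\partial_t\varphi\ge\Delta\varphi-\Lambda\varphi+\rho*g$. It follows that $\tilde v\ge v^k+\eta'/C$ on $\mathcal C_T$, with $C$ independent of $T$ and $k$.

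For large $T$ and then large $k$, we conclude that $\tilde v\ge v+e^{-\mu T}$ on $\mathcal C_T$. In addition, the extra forcing $\eta'$ makes $\tilde v$ a supersolution for $(z_h,y_h)$ there. By Proposition \ref{prop:threshold}, $\tilde v$ has a droplet in $\mathcal C_T$, at some time $t'$. The controlled solution $\tilde v+z_{h^k+g}$ is at least $1-2\theta$ on this droplet. Switching off the control at time $t'$ and translating in time hence gives an admissible control. Therefore
\[
\sqrt{2E}\le\sqrt{2E'}+\|g\|_{L^2}\le\sqrt{2E'}+CT^{(d+1)/2}e^{-\mu T/2},
\]
which is false if $T$ was chosen large enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
Take $T$ and $\nu$ from Lemma \ref{lem:sub} and put $\eps'=p(\nu)/2$. The cylinder $[0,2n^7]\times B(0,n^8)$ is calm with probability at least $\frac12$. By Borell's inequality \eqref{eq:borell}, with probability at least $1-e^{-E'/\sigma^2}$ we can write
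\[
(z,y)=(z_h,y_h)+(z',y')
\]
on this cylinder, with $\frac12\|h\|_{L^2}^2\le E'$ and $|z'|+|y'|\le\sigma^{1/2}$. In particular, $|z|+|y|\le M_0$.

Let $v^+$ be the solution in Lemma \ref{lem:sub} for this $h$. For small $\sigma$, the function $v$ is a subsolution to the equation for $v^+$, and $v\le v^+$ at time zero. Lemma \ref{lem:loc} gives $v(t,x)\le v^+(t,x)+\theta$ for $|x|\le n^8/2$. If $\mathcal C_T(t,x)$ is calm, then $|z_h|+|y_h|\le2\sigma^{1/2}$ on it, and hence $v^+(t,x)\le\theta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:poisson}}\label{sec:poisson}

The numbers $J_\sigma$ and $\PP(0\in\mathcal N)$ agree up to a polynomial factor in $n$, so we may prove \eqref{eq:arr} for the latter.

For the upper bound, apply Proposition \ref{prop:barrier} with initial time $-n^7$. On the event in that result we have $|U_0|\le M$, and $U_0+z\le0$ initially. Outside a further event with probability \eqref{eq:defects}, there are at most $n^2$ defects nearby. Then $\mathcal C_T(0,x)$ is calm for some $x\in B(0,n^3)$, so $U_0(0,x)\le2\theta$ and $0\notin\mathcal N$. Hence $\PP(0\in\mathcal N)\le2e^{-E'/\sigma^2}$ for every $E'<E$ and small $\sigma$.

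For the lower bound, pick an admissible $h$ with $\frac12\|h\|_{L^2}^2\le E+1$, and translate it so that it starts to act at time $-n^7/2$. The controlled solution exceeds $1-\theta/2$ on $B(0,R_0)$ at a fixed later time, which we take after $z_h$ and $y_h$ have returned to zero. Replace $\sigma\dot W$ by $\sigma\dot W+h$, and suppose that the cylinder defining $U_0$ is calm for the original noise. This has probability at least $\frac34$.

For any $\eps>0$ and small $\sigma$, Proposition \ref{prop:speed}(i) gives $U_0\ge-\eps$ on $B(0,n^8/2)$ at time $-n^7/2$. If $\eps$ is small, Lemma \ref{lem:loc} shows that $U_0$ develops a droplet along with the controlled solution. By \eqref{eq:grow}, it has a large droplet at the origin at time zero. The bound \eqref{eq:CMlow} now yields $\liminf\sigma^2\ln\PP(0\in\mathcal N)\ge-\frac12\|h\|_{L^2}^2$. This proves \eqref{eq:arr}. In particular, $L$ exceeds every power of $n$, and $L/L_*^{1/2}\to0$.

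We turn to the avoidance probabilities. The set $LA$ contains $(|A|+o(1))L^{d+1}n^{-10(d+1)}$ lattice cubes of side $n^{10}$ at mutual distance at least $n^9$. They meet $\mathcal N$ independently, each with probability $n^{10(d+1)}J_\sigma\to0$. Since $L^{d+1}J_\sigma=1$, we obtain $\limsup\PP(\mathcal N\cap LA=\emptyset)\le e^{-|A|}$.

Conversely, tile $\R^{1+d}$ by cubes of side $n^{10}$. Group them into large cubes of side $n^{11}$, separated by corridors that are one tile wide. The corridor tiles that meet $LA$ have total volume $O(L^{d+1}/n)$, so they contain a site with probability $O(1/n)$. There are $(|A|+o(1))L^{d+1}n^{-11(d+1)}$ large cubes that meet $LA$. They meet $\mathcal N$ independently, each with probability at most $n^{11(d+1)}J_\sigma$. This gives the matching lower bound. \qed

\section{Propagation}\label{sec:prop}

We now show that the stable phase spreads from the nucleation sites at speed $c_0$, despite the defects, and that it has no other source. Throughout this section $v=u-z$, the event $\mathcal G$ holds and $\sigma$ is small depending on the speed $c$ below.

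\begin{prop}[see \S\ref{sec:lower}]\label{prop:lower}
Fix $0<c<c_0$. Let $\gamma:\R\to\R^d$ be an affine path with speed at most $c$, and let $s\ge0$ satisfy $s+|\gamma(s)|\le L_*^{1/2}$. If $v$ has a large droplet at $(s,\gamma(s))$, then it has one at $(s',\gamma(s'))$ for some $s'\in[s+n^4,s+n^7]$.
\end{prop}

A point $(t,x)$ is \emph{active} if $v(t,x)>2\theta$. It is \emph{quiet} if $[t-n^3,t+n^4]\times B(x,n^5)$ is calm.

\begin{prop}[see \S\ref{sec:upper}]\label{prop:upper}
Fix $c>c_0$. Let $(t,x)$ be quiet and active, with $t\ge2n^7$ and $t+|x|\le L_*^{1/2}$. Then there is a quiet active point $(t',x')$ with
\[
n^7\le t'\le t,\qquad|x-x'|\le c(t-t')+3n^{10},
\]
such that either $t'<2n^7$, or $(t',x')$ lies within distance $2n^4$ of a nucleation site.
\end{prop}

\subsection{Proof of Proposition \ref{prop:lower}}\label{sec:lower}

Apply Proposition \ref{prop:speed} with $c<c_-<c_0$ and $\eps=\theta$. By (G2), there is $s_1\in[s+n^4,s+n^7-n^4]$ for which $[s_1,s_1+n^4]\times B(\gamma(s),n^9)$ is calm.

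Consider the tubes of radius $R'+2c\tau_0$ around the parallel paths
\[
\gamma_j=\gamma+jR''e_1,\qquad j=0,\dots,n^2,
\]
during the time interval $[s,s_1]$. We choose the constant $R''$ so large that no cell meets two tubes. By (G2), one of the tubes is calm. Its initial ball $B(\gamma_j(s),R)$ is contained in the large droplet. Divide $[s,s_1]$ into steps with lengths in $[\tau_0,2\tau_0]$, and apply Proposition \ref{prop:speed}(ii) along $\gamma_j$. This gives $v(s_1,\cdot)\ge1-\theta$ on $B(\gamma_j(s_1),R)$.

By \eqref{eq:grow}, the same bound holds on $B(\gamma_j(s_1),c_-n^4)$ at time $s'=s_1+n^4$. This ball contains $B(\gamma(s'),n^3)$, since $cn^4+2n^3\le c_-n^4$. \qed

\subsection{Proof of Proposition \ref{prop:upper}}\label{sec:upper}

The following lemma allows us to trace activity backwards through a group of defects.

\begin{lem}\label{lem:jump}
Let $(t,x)$ be quiet and active, with $t\ge2n^7$ and $t+|x|\le L_*/2$. Then either there is a nucleation site within distance $2n^4$ of $(t,x)$, or there is a quiet active point $(s,x')$ with $2n^4\le t-s\le n^7$ and $|x-x'|\le3n^8$.
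\end{lem}
\begin{proof}
By (G2), there is $s\in[t-n^7/2,t-2n^4]$ for which $[s-n^3,s+n^4]\times B(x,n^9)$ is calm. All points $(s,x')$ with $|x'-x|\le3n^8$ are then quiet. Suppose that none of them is active. Let $\hat x$ be a lattice point nearest to $x$, and put $\mathbf p=(\lfloor t\rfloor+n^4,\hat x)$. By (G3), it suffices to show that $\mathbf p\in\mathcal N^\eta$. Note that $|U^\eta_{\mathbf p}|\le M$ by (G1).

The constant $2\theta$ is a supersolution on calm sets. Lemma \ref{lem:loc} hence gives
\begin{equation}\label{eq:inactive}
v+z\le4\theta\qquad\text{on }[s,s+n^3]\times B(\hat x,n^8).
\end{equation}
Define the function $\zeta$ by
\[
\zeta(s)=-2M,\qquad\dot\zeta=\begin{cases}\eta-\kappa\zeta&\text{while }\zeta<0,\\ \eta-\Lambda\zeta&\text{afterwards.}\end{cases}
\]
It reaches zero after a time $\kappa^{-1}\ln(1+2M\kappa/\eta)\le n^3$. From time $s+n^3+1$ onwards we have $\zeta\ge\eta/(2\Lambda)$. Moreover,
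\[
\dot\zeta\le f(v+z+\zeta)-f(v+z)+\eta\qquad\text{on }B(\hat x,n^8).
\]
While $\zeta<0$, this follows from \eqref{eq:inactive} and $f'\le-\kappa$. Afterwards it only uses $|f'|\le\Lambda$, so defects play no role.

Thus $v+\zeta$ is a subsolution to the equation for $U^\eta_{\mathbf p}$, and $v+\zeta\le-M\le U^\eta_{\mathbf p}$ at time $s$. On $B(\hat x,n^8/2)$, the error in Lemma \ref{lem:loc} is $O(e^{Kn^7-n^8/2})$, which is much smaller than $\eta$. We conclude that
\[
U^\eta_{\mathbf p}\ge v+\frac{\eta}{3\Lambda}\ge v+e^{-\mu n^3}\qquad\text{on }\mathcal C_{n^3}(t,x).
\]
This cylinder is calm, $v(t,x)\ge\theta$, and $U^\eta_{\mathbf p}$ is a supersolution to \eqref{eq:v}. By Proposition \ref{prop:threshold}, $U^\eta_{\mathbf p}$ has a droplet in $\mathcal C_{n^3}(t,x)$. Since $(t,x)$ is quiet, \eqref{eq:grow} shows that this droplet expands at speed at least $c_0/2$ until time $\lfloor t\rfloor+n^4$. By then it covers $B(\hat x,n^3)$, so $\mathbf p\in\mathcal N^\eta$.
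\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Apply Proposition \ref{prop:speed} with $c_0<c_+<c$ and $\eps=\theta$. Starting from $(t,x)$, we construct a chain of quiet active points backwards in time.

Let $(s,\xi)$ be the current point. We stop if $s<2n^7$, or if there is a nucleation site within distance $2n^4$. Otherwise, Proposition \ref{prop:speed}(iii) provides an active point $(s-\tau_0,\xi')$ with $|\xi-\xi'|\le c_+\tau_0$. If this point is quiet, we move to it. If not, some defect meets
\[
[s-\tau_0-n^3,s+n^4]\times B(\xi,2n^5).
\]
In that case we \emph{jump} to the point provided by Lemma \ref{lem:jump}, and charge the jump to this defect. Every jump goes back at least $2n^4$ in time, so no defect is charged twice.

There are at most $n^2$ jumps in any time interval of length $n^{11}$. Indeed, up to the moment of a further jump the chain would have moved at most $c_+n^{11}+3n^{10}$ in this interval. The $n^2+1$ charged defects would then meet a single ball of radius $n^{12}$, contrary to (G2).

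Every point $(t',x')$ of the chain therefore satisfies
\[
|x-x'|\le c_+(t-t')+3n^{10}\big(1+n^{-11}(t-t')\big)\le c(t-t')+3n^{10}.
\]
In particular, the chain stays in the region where Lemma \ref{lem:jump} applies. Each move goes back between $\tau_0$ and $n^7$ in time, so the chain stops, and it does so at a time $t'\ge n^7$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:final}

Define $X_\sigma$ by \eqref{eq:X}, with $\Pi$ replaced by $L^{-1}\mathcal N$. The joint law of $X_\sigma$ at finitely many points is determined by the probabilities that $L^{-1}\mathcal N$ avoids unions of cones. By Proposition \ref{prop:poisson}, it converges to the corresponding law for $X$. We claim that
\begin{equation}\label{eq:claim}
u^\sigma(Lt,Lx)-X_\sigma(t,x)\to0\quad\text{in probability}
\end{equation}
whenever $t>0$ and $\dist(x,\mathcal O)\ne c_0t$.

Fix a small $\eps>0$. Let $\mathcal K^+$ be the $\eps$-neighbourhood of the backward cone from $(t,x)$ with slope $c_0+\eps$, and put
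\[
\mathcal K^-=\{(s,x'):\eps<s<t-\eps,\ |x-x'|<(c_0-\eps)(t-s)\}.
\]
The probability that $\mathcal N$ meets $L(\mathcal K^+\setminus\mathcal K^-)$ has a limit that vanishes as $\eps\to0$, so we may discard this event. We may also assume that $\mathcal G$ holds and that the ball of radius $n^{12}$ around $(Lt,Lx)$ is calm. Then $|z(Lt,Lx)|\le\sigma^{1/2}$, and $-\eps\le v(Lt,Lx)\le1+\eps$ by Proposition \ref{prop:speed}(i).

\emph{The case $X_\sigma(t,x)=1$.} If there is a site $\mathbf p\in\mathcal N\cap L\mathcal K^-$, then $v\ge U_{\mathbf p}$ by (G1) and the comparison principle. Hence $v$ has a large droplet at $\mathbf p$. Otherwise $\dist(x,\mathcal O)<c_0t$, and for small $\eps$ we can fix $x'\in\mathcal O$ with $|x-x'|<(c_0-\eps)t$. By (H$u_0$) and \eqref{eq:tail}, $v$ has a large droplet at $(0,Lx')$ with probability tending to one.

In both situations the droplet is joined to $(Lt,Lx)$ by a line with speed at most $c_0-\eps$. Repeated use of Proposition \ref{prop:lower} gives a large droplet on this line at some time in $[Lt-2n^7,Lt-n^7]$. The rest of the line lies well inside the calm ball, so Proposition \ref{prop:speed}(ii) yields $v(Lt,Lx)\ge1-\eps$.

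\emph{The case $X_\sigma(t,x)=0$.} Now $\mathcal N\cap L\mathcal K^+=\emptyset$, and $\dist(x,\mathcal O)>(c_0+2\eps)t$ for small $\eps$. Suppose that $v(Lt,Lx)>\eps$. Proposition \ref{prop:speed}(iii) gives an active point at bounded distance from $(Lt,Lx)$, and this point is quiet. Apply Proposition \ref{prop:upper} with $c=c_0+\eps/2$. The chain cannot end near a nucleation site, because such a site would lie in $L\mathcal K^+$. Hence there is a quiet active point in
\[
[n^7,2n^7]\times B\big(Lx,(c_0+\eps)Lt\big).
\]

Choose $dE/(d+1)<E'<E$, and cover this spatial ball by $O(L^d)$ balls of radius $n^8/2$. On the doubled balls, $v(0,\cdot)+z(0,\cdot)=u_0^\sigma$ tends to zero uniformly by (H$u_0$). By Proposition \ref{prop:barrier}, the probability that such a point exists on $\mathcal G$ is $O(L^de^{-E'/\sigma^2})$. This tends to zero by \eqref{eq:arr}. Letting $\eps\to0$ proves \eqref{eq:claim}, and with it the convergence of finite-dimensional distributions.

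Finally, $|u^\sigma|\le2M$ on $\mathcal R$ when $\mathcal G$ holds. Dominated convergence and \eqref{eq:claim} show that $u^\sigma(L\,\cdot,L\,\cdot)-X_\sigma\to0$ in probability in $L^1_{\rm loc}$. Each $X_\sigma$ is zero or the indicator of the strict epigraph of a $c_0^{-1}$-Lipschitz function of $x$. Such indicators form a relatively compact subset of $L^1_{\rm loc}$, so the laws of $X_\sigma$ are tight. For every test function $\varphi$, the moments of the bounded variables $\int\varphi X_\sigma$ converge to those of $\int\varphi X$, by the convergence of finite-dimensional distributions. This identifies the limit. \qed

\appendix
\section{Gaussian estimates}\label{app}

Under (Hq), the kernels $S*\rho$ and $\tilde S*\rho$ are square integrable, compactly supported and vanish for $t<0$. Their translates depend H\"older continuously on the shift in $L^2(\R^{1+d})$. For white noise, this is where $d=1$ is needed. Consequently,
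\begin{equation}\label{eq:CS}
\sup\big(|z_h|+|y_h|\big)\le C_S\|h\|_{L^2},
\end{equation}
and weak convergence of $h$ implies locally uniform convergence of $(z_h,y_h)$. If $h$ equals a constant $\eta$ on a sufficiently large ball around a point, then $(z_h,y_h)=(0,\eta)$ at that point.

The pair $(z,y)$ is a continuous stationary Gaussian field with finite range of dependence. The standard tail bound for Gaussian suprema gives, for each unit cell and all $r\ge0$,
\begin{equation}\label{eq:tail}
\PP\Big(\sup_{\rm cell}\big(|z|+|y|\big)>r\Big)\le Ce^{-r^2/(C\sigma^2)}.
\end{equation}

For $k\in L^2(\R^{1+d})$ and a measurable set $A$, the Cameron--Martin formula states that
\[
\PP(\dot W\in A)=\mathbb E\big[\mathbf 1_A(\dot W+k)\,e^{-\langle k,\dot W\rangle-\|k\|^2/2}\big].
\]
Here $\langle k,\dot W\rangle$ is a centred Gaussian with variance $\|k\|^2$. This implies
\begin{equation}\label{eq:TV}
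\big|\PP(\dot W+k\in A)-\PP(\dot W\in A)\big|\le\|k\|,
\end{equation}
together with
\begin{equation}\label{eq:CMlow}
\PP(\dot W+k\in A)\ge\tfrac34\quad\Longrightarrow\quad\PP(\dot W\in A)\ge\tfrac12e^{-\|k\|^2/2-2\|k\|}.
\end{equation}

Lastly, restrict $(z,y)$ to a compact set, and let $\mathcal B$ be a closed set of pairs of continuous functions with $\PP((z,y)\in\mathcal B)\ge\frac12$. Borell's Gaussian isoperimetric inequality \cite{Bor} gives, for all $r\ge0$,
\begin{equation}\label{eq:borell}
\PP\big((z,y)\in\mathcal B+\{(z_h,y_h):\|h\|_{L^2}\le r\}\big)\ge1-e^{-r^2/(2\sigma^2)}.
\end{equation}

\begin{thebibliography}{99}
\bibitem{AW} D.~G. Aronson and H.~F. Weinberger (1978), Multidimensional nonlinear diffusion arising in population genetics. \emph{Adv. Math.} \textbf{30}, 33--76.
\bibitem{Avr} M. Avrami (1939), Kinetics of phase change. I. General theory. \emph{J. Chem. Phys.} \textbf{7}, 1103--1112.
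\bibitem{Bar} F. Barret (2015), Sharp asymptotics of metastable transition times for one dimensional SPDEs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{51}, 129--166.
\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg (1997), Further qualitative properties for elliptic equations in unbounded domains. \emph{Ann. Scuola Norm. Sup. Pisa} \textbf{25}, 69--94.
\bibitem{BG} N. Berglund and B. Gentz (2013), Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond. \emph{Electron. J. Probab.} \textbf{18}, no.~24.
\bibitem{Bor} C. Borell (1975), The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} \textbf{30}, 207--216.
\bibitem{BHH} M. van den Bosch, C.~H.~S. Hamster and H.~J. Hupkes (2025), Conditional speed and shape corrections for travelling wave solutions to stochastically perturbed reaction-diffusion systems. arXiv:2502.02164.
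\bibitem{BH1} M. van den Bosch and H.~J. Hupkes (2024), Multidimensional stability of planar travelling waves for stochastically perturbed reaction-diffusion systems. arXiv:2406.04232.
\bibitem{BH2} M. van den Bosch and H.~J. Hupkes (2025), Local phase tracking and metastability of planar waves in stochastic reaction-diffusion systems. arXiv:2504.09350.
\bibitem{BdHS} A. Bovier, F. den Hollander and C. Spitoni (2010), Homogeneous nucleation for Glauber and Kawasaki dynamics in large volumes at low temperatures. \emph{Ann. Probab.} \textbf{38}, 661--713.
\bibitem{CM} R. Cerf and F. Manzo (2013), Nucleation and growth for the Ising model in $d$ dimensions at very low temperatures. \emph{Ann. Probab.} \textbf{41}, 3697--3785.
\bibitem{DS} P. Dehghanpour and R.~H. Schonmann (1997), Metropolis dynamics relaxation via nucleation and growth. \emph{Comm. Math. Phys.} \textbf{188}, 89--119.
\bibitem{DM} Y. Du and H. Matano (2010), Convergence and sharp thresholds for propagation in nonlinear diffusion problems. \emph{J. Eur. Math. Soc.} \textbf{12}, 279--312.
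\bibitem{DN} R. Durrett and C. Neuhauser (1994), Particle systems and reaction-diffusion equations. \emph{Ann. Probab.} \textbf{22}, 289--333.
\bibitem{FJ} W.~G. Faris and G. Jona-Lasinio (1982), Large fluctuations for a nonlinear heat equation with noise. \emph{J. Phys. A} \textbf{15}, 3025--3055.
\bibitem{FM} P.~C. Fife and J.~B. McLeod (1977), The approach of solutions of nonlinear diffusion equations to travelling front solutions. \emph{Arch. Ration. Mech. Anal.} \textbf{65}, 335--361.
\bibitem{Hai} M. Hairer (2014), A theory of regularity structures. \emph{Invent. Math.} \textbf{198}, 269--504.
\bibitem{HH1} C.~H.~S. Hamster and H.~J. Hupkes (2020), Travelling waves for reaction--diffusion equations forced by translation invariant noise. \emph{Physica D} \textbf{401}, 132233.
\bibitem{HH2} C.~H.~S. Hamster and H.~J. Hupkes (2020), Stability of traveling waves on exponentially long timescales in stochastic reaction-diffusion equations. \emph{SIAM J. Appl. Dyn. Syst.} \textbf{19}, 2469--2499.
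\bibitem{JM} W.~A. Johnson and R.~F. Mehl (1939), Reaction kinetics in processes of nucleation and growth. \emph{Trans. AIME} \textbf{135}, 416--442.
\bibitem{Kol} A.~N. Kolmogorov (1937), On the statistical theory of the crystallization of metals. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{1}, 355--359.
\bibitem{Lie} G.~M. Lieberman (1996), \emph{Second Order Parabolic Differential Equations}. World Scientific.
\bibitem{MacL} J. MacLaurin (2023), Phase reduction of waves, patterns, and oscillations subject to spatially extended noise. \emph{SIAM J. Appl. Math.} \textbf{83}, 1215--1244.
\bibitem{Pol} P. Pol\'a\v{c}ik (2011), Threshold solutions and sharp transitions for nonautonomous parabolic equations on $\R^N$. \emph{Arch. Ration. Mech. Anal.} \textbf{199}, 69--97.
\bibitem{SS} M. Salins and K. Spiliopoulos (2021), Metastability and exit problems for systems of stochastic reaction--diffusion equations. \emph{Ann. Probab.} \textbf{49}, 2317--2370.
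\bibitem{ScS} R.~H. Schonmann and S.~B. Shlosman (1998), Wulff droplets and the metastable relaxation of kinetic Ising models. \emph{Comm. Math. Phys.} \textbf{194}, 389--462.
\bibitem{Zla} A. Zlato\v{s} (2006), Sharp transition between extinction and propagation of reaction. \emph{J. Amer. Math. Soc.} \textbf{19}, 251--263.
\end{thebibliography}

\end{document}
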